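\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\tS}{\widetilde\Sigma}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\tT}{\widetilde\Theta}
\newcommand{\nin}{\noindent}

\begin{document}

\title{Hadamard's problem for Maxwell's equations\\ on four-dimensional space-times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a four-dimensional Lorentzian manifold on which Maxwell's equations satisfy Huygens' principle is, locally on a dense open subset, conformally flat or conformal to a plane wave. This was known for conformally vacuum metrics and for the Petrov types N, D and III. We treat the remaining types, including the generic type~I. The proof continues the tail of the Green kernel along a light ray to complex conjugate points. Its vanishing forces a cubic form to take matching values at the multiple points of a family of lines in $\PP^3$. We show that this form extends to $\PP^3$, and that the extension defines a flat contact projective structure on the space of light rays. This part of the argument applies to all analytic normally hyperbolic systems.
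\end{abstract}

\tableofcontents

\section{Introduction}

{\bf Huygens' principle.}
Let $(M,g)$ be a four-dimensional Lorentzian manifold and $P$ a normally hyperbolic operator on a vector bundle over $M$. On a small convex domain, the difference $G(x,y)$ of its retarded and advanced Green kernels consists of a term supported on the light cone and a {\it tail}, which is smooth up to the cone. We call $P$ a {\it Huygens operator} if the tail vanishes. Maxwell's equations $dF=d{*}F=0$ are solved by the kernel $d_xd_yG$, where $G$ belongs to the Hodge operator on $1$-forms. They satisfy {\it Huygens' principle} if $d_xd_yG$ is supported on the light cone (\cite{Ku68,GW74,Gu88}). This means that a flash of light leaves no afterglow. The property depends only on the conformal class of $g$.

{\bf Hadamard's problem.}
Hadamard asked for a list of all scalar Huygens operators (\cite{Ha23}). G\"unther found curved examples on the {\it plane waves}
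\[ g=-2\,du\,dw+h_{ij}(u)\,dx^idx^j \]
(\cite{Gu65}), and K\"unzle showed that Maxwell's equations satisfy Huygens' principle on plane waves (\cite{Ku68}). Hadamard's problem for Maxwell's equations asks whether there are further examples, up to conformal changes. Our main result is that there are none.

\begin{thm}\label{thm:main}
Suppose that Maxwell's equations satisfy Huygens' principle on the smooth four-dimensional Lorentzian manifold $(M,g)$. Then every point of a dense open subset has a neighborhood which is conformally flat or conformal to an open subset of a plane wave.
\end{thm}

{\bf Quadratic eikonals.}
Most of the proof does not depend on the equation. A {\it quadratic eikonal} is a real function $\phi(x,p)$, polynomial of degree at most two in $p\in\R^2$, such that, for each $x$, the covectors $d_x\phi(x,p)$ are null and their directions fill an open subset of the celestial sphere.

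\begin{thm}\label{thm:struct}
Let $g$ be real analytic. Suppose that Maxwell's equations satisfy Huygens' principle, or that some vector bundle of positive rank carries a Huygens operator with analytic coefficients. Then every point of a dense open subset has a neighborhood on which either the Petrov type is {\rm O, N} or {\rm D}, or $g$ has a quadratic eikonal.
\end{thm}

The last alternative cannot be narrowed, because every analytic metric with a quadratic eikonal carries a scalar Huygens operator (Proposition~\ref{prop:scalar}).

{\bf Analytic continuation of the tail.}
The Jacobi fields along a light ray that vanish at a given point form a line in $\PP^3$, and two points are conjugate if their lines meet. On each line the light cone of the point defines a cubic form $c$. Up to a non-zero factor, the jump of the Green kernel across the cone is a rational function of finitely many data at the two end points. Its vanishing therefore persists on the Zariski closure of these data, where complex conjugate pairs appear. The leading pole at such a pair shows that the two cubic forms agree at the common point of the two lines.

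{\bf The Extension Theorem.}
The main step is to show that the forms $c$ are the restrictions of one cubic polynomial (Theorem~\ref{thm:ext}). This is not difficult if the family of lines is transcendental. If it is algebraic, the lines sweep out a ruled surface whose degree and singularities are not known in advance, and most of our work concerns this case. We use a Chern class inequality for a reflexive sheaf attached to $c$, and plane sections containing three rulings.

The paper is organized as follows. Section~\ref{sec:2} introduces light rays and Jacobi curves. In Section~\ref{sec:3} we continue the tail. Section~\ref{sec:4} describes the ruled surfaces of the algebraic case, and Section~\ref{sec:5} contains the Extension Theorem. Theorem~\ref{thm:struct} is proved in Section~\ref{sec:6} and Theorem~\ref{thm:main} in Section~\ref{sec:7}. Section~\ref{sec:8} lists some remaining questions.

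{\bf Relation to earlier work.}
G\"unther and W\"unsch settled the conformally vacuum case (\cite{GW74}). Carminati and McLenaghan began a treatment by Petrov types, based on the first Taylor coefficients of the tail (\cite{CM}). For Maxwell's equations it was completed for type N (see \cite{Wu94}), type D (\cite{Wu89,MW90}) and type III (\cite{MS96}). We use the results for the types N and D, but not the computer-assisted result for type III.

For the contact manifold of complex light rays we refer to \cite{LB83}, and for Jacobi curves to \cite{AZ02}. Lemma~\ref{lem:null}(a) describes the twistor distribution of \cite{AN14}. Section~\ref{sec:7} extends Ward's progressing waves on plane waves (\cite{Wa87}), and Lemma~\ref{lem:chern} uses the Serre construction (\cite{Ha80}). The Extension Theorem resembles the converse of Abel's theorem (\cite{Gr76}).

\section{Preliminaries and notations}\label{sec:2}

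This section collects the known results that we use and sets up the geometry of light rays. Until Subsection~\ref{subsec:smooth}, the metric is real analytic. We complexify it locally and assume that the Weyl tensor does not vanish.

\subsection{Known necessary conditions}

\begin{itemize}
\item[(H1)] If Maxwell's equations satisfy Huygens' principle, then the Bach tensor vanishes (\cite{GW74}; condition III in \cite{MS96}).
\item[(H2)] In this case no open subset has Petrov type D, and an open subset of type N is locally conformal to a plane wave (\cite{CM,Wu89,MW90,Wu94}; see \cite[\S 1]{MS96}). This holds for smooth metrics.
\item[(H3)] If $\Box+A^a\nabla_a$ is a scalar Huygens operator, then the Bach tensor is a non-zero constant multiple of the electromagnetic energy-momentum tensor of $dA$ (\cite{Gu52}; condition III in \cite{AMS99}).
\end{itemize}

\subsection{Light rays and skies}

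Let $\cF$ be the bundle of complex null directions. Its fibers, the {\it celestial spheres}, are smooth quadrics. Near a real point of $\cF$, the light rays form a contact $5$-manifold $\cN$. The rays through a point $x$ form a Legendrian surface, the {\it sky} of $x$.

We choose real Darboux coordinates on $\cN$ with contact form $\theta=du-q\,dp$, and identify the contact planes with $\C^4$ by $(dp,dq)$. We write
\[ \omega\big((\xi,\eta),(\xi',\eta')\big)=\eta\xi'-\xi\eta' \]
and $J_v$ for the horizontal vector field defined by $v\in\C^4$. A Lagrangian plane defines a {\it contact line} in $\PP^3$. The contact lines through a point $v$ are the lines through $v$ in the plane $v^\perp$, and all contact lines form a smooth quadric $Q\subseteq\PP^4$.

After a linear change of $(p,q)$, the sky of $x$ is the graph $u=\phi(x,p)$, $q=\phi_p(x,p)$. Then $\theta$ pulls back to the null covector $d_x\phi$. The tangent plane of the sky is
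\[ \Lambda=\{(\xi,S\xi):\xi\in\C^2\},\qquad S=\phi_{pp}. \]
We use $\xi$ as a coordinate on $\Lambda$. For $v\in\Lambda$, let $V_v$ be the tangent vector of the celestial sphere which projects to $v$. Then
\begin{equation}\label{eq:c}
c(a,v,w):=\omega(V_av,w),\qquad a,v,w\in\Lambda,
\end{equation}
is the symmetric form $\phi_{ppp}$. It transforms as a tensor under linear symplectic changes of $(p,q)$. We put $c(v):=c(v,v,v)$.

Let $t$ be a parameter along the rays, and let a dot denote $\partial_t$. Lifting $J_v$ at constant $t$, we have $V_v=J_v+\beta(v)\partial_t$ for some $\beta\in\Lambda^*$, so that
\begin{equation}\label{eq:cS}
c(v,\cdot,\cdot)=J_vS+\beta(v)\dot S .
\end{equation}
The symmetry of $c$ gives
\begin{equation}\label{eq:beta}
\beta(v)\dot S(w,\cdot)-\beta(w)\dot S(v,\cdot)=(J_wS)(v,\cdot)-(J_vS)(w,\cdot).
\end{equation}
This linear system determines $\beta$ wherever $\dot S$ is invertible.

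\subsection{Jacobi curves}

Along a ray $\gamma$, the lines $L_t:=\PP\Lambda_t$ form the {\it Jacobi curve} in $Q$. The contact plane at $\gamma$ is the space of screen Jacobi fields, and $\Lambda_t$ consists of those vanishing at $\gamma(t)$. Evaluation against a parallel null frame of the screen defines, through $\omega$, a basis $v_\pm(t)$ of $\Lambda_t$. Choose a conformal scale with ${\rm Ric}(\dot\gamma,\dot\gamma)=0$ and an affine parameter. On a real ray the Jacobi equation then reads
\begin{equation}\label{eq:jacobi}
\ddot v_+=-\Psi_0v_-,\qquad \ddot v_-=-\overline{\Psi_0}\,v_+,
\end{equation}
where $\Psi_0$ is the Weyl quartic, evaluated on the spinor of $\dot\gamma$. The form $\dot S(v,w)=\omega(\dot v,w)$ is a non-zero multiple of the screen metric. Its null vectors $v_\pm$ correspond to the two generators of the celestial sphere.

\begin{lem}\label{lem:hyper}
Suppose that $\Psi_0\neq0$ along a real ray. Then the Jacobi curve is not a conic. It lies in a hyperplane if and only if $\Psi_0/\overline{\Psi_0}$ is constant.
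\end{lem}

\begin{proof}
Put $e=v_+\wedge v_-$ and $e_\pm=v_\pm\wedge\dot v_\pm$. Then $e,\dot e,\ddot e,e_+,e_-$ is a basis of $\C^5$. By \eqref{eq:jacobi}, $\dddot e=2\overline{\Psi_0}e_+-2\Psi_0e_-$ and $\dot e_\pm\in\C e$. Both assertions follow.
\end{proof}

\begin{lem}\label{lem:null}
Let $v$ be a local section of $\C v_+$ or $\C v_-$. Put $V=V_v$, $U=[\partial_t,V]$, $\alpha=Vv$ and $\cD={\rm span}\{\partial_t,V,U\}$.
\begin{itemize}
\item[\rm(a)] $[V,\cD]\subseteq\cD$, and $[\partial_t,U]\notin\cD$ at generic points.
\item[\rm(b)] $\omega(Uv,v)=\omega(\alpha,\dot v)$ and $\partial_t\,\omega(\alpha,v)=3\,\omega(\alpha,\dot v)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Write null vectors as products $\pi\tilde\pi$ of spinors, where $V$ moves $\tilde\pi$. Then $\cD$ is spanned by $V$ and the horizontal lift of the null plane of $\pi$. This plane does not depend on $\tilde\pi$, which gives the first assertion. The bracket of two of its horizontal fields moves $[\pi]$ at a rate given by the Weyl quartic at $\pi$.

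\nin(b) The field $U$ projects to $\dot v$. Applying $[V,U]\in\cD$ to the functions $p,q$, we get $V\dot v-Uv\in{\rm span}\{v,\dot v\}\subseteq v^\perp$. Applying $V$ to $\omega(\dot v,v)=0$, we get $\omega(V\dot v,v)=\omega(\alpha,\dot v)$. This proves the first formula. The second follows with $\dot\alpha=V\dot v+Uv$.
\end{proof}

\subsection{Generic rays}

Let $Y_\gamma\subseteq Q$ be the Zariski closure of the Jacobi curve, and $Z_\gamma$ the Zariski closure of the curve $t\mapsto(S,c)$. Both are irreducible. For each degree, the space of polynomials vanishing on these curves has constant dimension, and varies holomorphically, for $\gamma$ outside a proper analytic subset. By Baire's theorem, a dense set of real rays avoids all these subsets. We fix such a ray and shrink $\cN$ around it.

Each algebraic construction below, such as normalization, passage to components or Puiseux expansion, can be carried out in families after removing another proper analytic subset. We may therefore assume that the resulting objects depend holomorphically on $\gamma$ and have constant numerical invariants. We usually omit $\gamma$ from the notation.

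\section{Analytic continuation of the tail}\label{sec:3}

From now on we assume the hypothesis of Theorem~\ref{thm:struct}. Its proof uses Huygens' principle only through the following proposition.

\subsection{Matching at conjugate pairs}

\begin{prop}\label{prop:match}
There is a dense Zariski open subset $Z^\circ\subseteq Z$ with the following property. If $(S,c),(S',c')\in Z^\circ$, $S\neq S'$ and $(S-S')\xi=0$, then $c(\xi)=c'(\xi)$.
\end{prop}

\begin{proof}
Solving the transport equations, we obtain an analytic formal symbol $a\sim\sum\tau^{-j}a_j(x,p)$ with invertible matrix $a_0$ and $P(e^{i\tau\phi}a)\sim0$. Superposition of these solutions is an elliptic Fourier integral operator which parametrizes the microlocal solutions near $\gamma$. Since $G$ is a Fourier integral operator associated with the null geodesic flow (\cite{DH72}), we have microlocally
\begin{equation}\label{eq:G}
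G(x,y)=\iint e^{i\tau(\phi(x,p)-\phi(y,p))}\,a(x,p,\tau)\,b(y,p,\tau)\,\tau\,dp\,d\tau .
\end{equation}
Here $b\sim\sum\tau^{-j}b_j$ is elliptic and solves the adjoint transport equations. Its jets along $\gamma$ are therefore analytic in $t$. The kernel $d_xd_yG$ has the same form, with an additional factor $\tau^2$ and leading amplitude proportional to $(d\phi\wedge a_0)(d\phi\wedge b_0)$.

Take $x=\gamma(t)$ and $y=\gamma(s)$ with $s\neq t$. The phase has a critical point in $p$, with Hessian $\Delta S=S(t)-S(s)$ and third derivative $\Delta c=c(t)-c(s)$. Using frames transported along $\gamma$, we choose a scalar component of the kernel whose leading amplitude at this point is a product $f_1(t)f_2(s)\neq0$. For Maxwell's equations, a radiative screen component has this property.

Integration over $p$ yields the symbol of a distribution conormal to the light cone. As the distribution is supported on the cone, the coefficient of $\tau^{-1}$ vanishes. This is the term of relative order $j$ in the stationary phase expansion, where $j=1$ for $G$ and $j=3$ for $d_xd_yG$. By \cite[Thm.~7.7.5]{Ho90}, it is $|\det\Delta S|^{-1/2}$ times a polynomial in $(\Delta S)^{-1}$ and finitely many jets at $s$ and $t$. Its degree in $(\Delta S)^{-1}$ is at most $3j$, and its part of degree $3j$ is a non-zero constant times
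\[ f_1(t)f_2(s)\,\big\langle(\Delta S)^{-1}\partial_p,\partial_p\big\rangle^{3j}\,\Delta c(p)^{2j}. \]

Multiplication with $(\det\Delta S)^{3j}$ gives a polynomial identity between the jets at $s$ and $t$. It persists on $Z'\times Z'$, where $Z'$ is the Zariski closure of the curve of these jets. If $\Delta S$ has rank one and kernel $\C\xi$, its adjugate is a non-zero multiple of $\xi\xi^\top$. The identity then reduces to $f_1f_2\,\Delta c(\xi)^{2j}=0$. Finally, the image of $\{f_1f_2\neq0\}\subseteq Z'$ contains a dense open subset of $Z$.
\end{proof}

\subsection{Curves met by all lines}

\begin{lem}\label{lem:descent}
Let $K_\gamma\subseteq\PP^3$ be a holomorphic family of algebraic curves. Let $v$ be a local section of $\Lambda$, normalized in an affine chart, which lies on $K_\gamma$ and is not constant in $t$. Then $V_vv=\alpha(\gamma,v)$ does not depend on the choice of a generic line of $Y$ through $v$. In particular, these lines satisfy
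\begin{equation}\label{eq:first}
c(v+xw)=\omega(\alpha,v)+3x\,\omega(\alpha,w)+O(x^2),\qquad w\in\Lambda .
\end{equation}
\end{lem}

\begin{proof}
Let $v'$ be tangent to $K_\gamma$. Applying $V_v$ to the equations of the family shows that $(\gamma,v)$ determines $V_vv$ modulo $v'$. If $\omega(v',v)\neq0$, the remaining component is determined by $\omega(V_vv,v)=c(v)$. By Proposition~\ref{prop:match}, this number does not depend on the line. The resulting identities are algebraic in $(S,c)$, so they hold on $Z$.

If $\omega(v',v)=0$, then $v$ is null for $\dot S$. The map $\cF\to\bigcup_\gamma K_\gamma$ is generically \'etale. It sends ${\rm span}\{\partial_t,V_v\}$ to the plane of all vectors whose projection to $\cN$ lies in $\C v$. By Lemma~\ref{lem:null}(a), $V_v$ spans the only line in this plane field which preserves the derived distribution. This description does not refer to the line of $Y$.

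Formula \eqref{eq:first} now follows from \eqref{eq:c}.
\end{proof}

\begin{lem}\label{lem:circle}
Let $V=V_v$ for a local section $v$ of $\Lambda$. Either the integral curves of $V$ are plane sections of the celestial spheres, or $\Lambda$ is generically the projection of the common kernel of the forms $\mathcal L_V^j\theta$, $0\le j\le3$.
\end{lem}

\begin{proof}
These forms are the derivatives of the null covector $d_x\phi$ along $V$. If they are linearly dependent everywhere, the integral curves are planar. Where they are independent, they span $T_x^*M$, so their common kernel is the tangent plane of the celestial sphere.
\end{proof}

\subsection{Jacobi curves in a hyperplane}

\begin{prop}\label{prop:linear}
If the Jacobi curves of an open set of rays lie in hyperplanes, then the Petrov type is {\rm N} or {\rm D}.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:hyper}, the Jacobi equation splits along the principal axes of the tidal curvature. Thus $\Lambda$ is spanned by $v_i=a_i+s_ib_i$, $i=1,2$, where the basis $a_1,b_1,a_2,b_2$ depends only on $\gamma$. As $\Psi_0\neq0$, the Schwarzian derivatives of $s_1$ and $s_2$ differ. We may therefore assume that $s_2$ is not a rational function of $s_1$.

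A generic fiber of $s_1$ in $Z^\circ$ then contains different values of $s_2$. By Proposition~\ref{prop:match}, $c(v_1)$ is constant on this fiber, hence rational in $s_1$. By \eqref{eq:c}, the same holds for $V_{v_1}s_1$. So $V_{v_1}$ is rational in $s_1$, in the coordinates $(\gamma,s_1)$ on $\cF$. The second alternative in Lemma~\ref{lem:circle} would make $s_2$ rational in $s_1$. Hence the integral curves of $V_{v_1}$ are circles.

Let $\zeta$ be a stereographic coordinate on a real celestial sphere, and $\Psi(\zeta)$ the Weyl quartic, with all zeros finite. The principal axes are the directions in which $d\zeta^2/\Psi$ is real. So the function $\zeta(z)$ defined by $\zeta'^2=\pm\Psi(\zeta)$ maps an open set of horizontal lines to circles. Its Schwarzian derivative $\pm(\frac12\Psi''-\frac38\Psi'^2/\Psi)$ is therefore real on an open set, hence constant. It follows that $\Psi$ has no simple zero.
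\end{proof}

Until the end of Section~\ref{sec:6}, we assume that $Y$ {\bf is not contained in a hyperplane}. In particular, no line in $\PP^3$ meets all lines of $Y$.

\section{Algebraic Jacobi curves}\label{sec:4}

In this section $Y$ is a curve, of degree $d\ge4$. Let $X$ be its normalization and $g_X$ the genus of $X$. The surface $\tS=\PP\Lambda\to X$ maps finitely and birationally onto a ruled surface $\Sigma\subseteq\PP^3$ of degree $d$. We write $H$ and $F$ for the classes of a plane section and a fiber on $\tS$.

The curves $X_\gamma$ form a family $\overline\cF\to\cN$. By \eqref{eq:cS} and \eqref{eq:beta}, $\beta$ and $c$ are meromorphic on $\overline\cF$. The integrability of the sky foliation, and the fact that $\theta$ maps its leaves into quadrics, are expressed by meromorphic identities. Near a generic point, $\overline\cF$ is therefore again a bundle of null directions of a complex conformal $4$-manifold. So the preceding lemmas apply on all sheets of $\Sigma$.

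\subsection{The multiple curves}

Let $\tG\subseteq\tS$ be the bisection traced by $v_\pm$, and $\Gamma\subseteq\Sigma$ its image. It has one or two components, and these are non-planar by \eqref{eq:jacobi}. Since $v_-=\overline{v_+}$ on real rays, $\Sigma$ has the same multiplicity $m\ge1$ along both. Let $\delta=\deg\Gamma$. For generic $v\in\Gamma$, the plane $v^\perp$ osculates $\Gamma$ at $v$. It contains $m$ rulings, each with a second point on $\Gamma$. Thus
\begin{equation}\label{eq:delta}
\delta\ge m+3 .
\end{equation}
Let $\kappa$ be the sum of $a-1$ over the multiplicities $a$ of all branches of $Y$. As $\tG$ is defined by $\dot S$,
\begin{equation}\label{eq:kappa}
\tG\equiv2H+(2g_X-2-\kappa)F,\qquad m\delta=2d+2g_X-2-\kappa .
\end{equation}

Let $\Theta$ be the union of the singular curves of $\Sigma$ which are neither rulings nor components of $\Gamma$, and $\tT$ its preimage. No component of $\Theta$ is a line. A generic ruling meets the singular locus only at generic points of $\Gamma\cup\Theta$. All sheets through these points are smooth, because $\dot S$ is generically invertible.

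At a generic point $v\in\Theta$, no sheet is tangent to $v^\perp$, since $\dot S(v,v)\neq0$. Each ruling through $v$ is therefore transversal to the other sheets.

At a generic point of $\Gamma$, let $v(u)$ be a parametrization in an affine chart. We use the coordinates $(u,x,y)\mapsto v(u)+xv''(u)+yv'''(u)$. The rulings have directions $w_i=v''+\lambda_iv'$ with distinct $\lambda_i(u)$. By Taylor's formula, the sheets are
\begin{equation}\label{eq:sheets}
y=-\lambda_i(u)x^2+O(x^3),\qquad i=1,\dots,m .
\end{equation}
Each ruling thus has intersection multiplicity two with the other sheets.

Let $m_1,\dots,m_j$ be the multiplicities of $\Sigma$ at the points where a generic ruling $L_t$ meets $\Theta$. Counting the zeros of $\det(S-S(t))$ on $X$, we obtain
\begin{equation}\label{eq:count}
d-2=4(m-1)+\sum_{i=1}^j(m_i-1).
\end{equation}

\begin{lem}\label{lem:lip}
Near a generic point of $\Gamma$ there is a holomorphic function $h$ on $\PP^3$ with $c=h+O(x^2)$ on all sheets. Near a generic point of $\Gamma\cup\Theta$, $c$ is a Lipschitz function on $\Sigma$. It is holomorphic there if there are at most two sheets.
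\end{lem}

\begin{proof}
Put $h=\omega(\alpha,v)+3x\,\omega(\alpha,v'')$, with $\alpha=\alpha(u)$ from Lemma~\ref{lem:descent}. By Lemma~\ref{lem:null}(b), the derivative of $h$ along $w_i$ is $3\omega(\alpha,w_i)$. So the first assertion follows from \eqref{eq:first}. Along $\Gamma$, the other assertions now follow from \eqref{eq:sheets}. Along $\Theta$, they follow from Proposition~\ref{prop:match} and transversality.
\end{proof}

\subsection{The multiple rulings}

\begin{lem}\label{lem:regular}
Let $t$ be a local parameter on $X$, chosen such that a given point lies at $t=0$ for all $\gamma$. Then $\beta$ is holomorphic at $t=0$, and it vanishes there if $\det\dot S(0)=0$. In particular, $c\in H^0(\tS,\cO(3H))$.
\end{lem}

\begin{proof}
We use a chart in which $S(0)$ is finite. If $\dot S(0)$ is invertible, then $\beta$ is holomorphic by \eqref{eq:beta}. Suppose that $\beta$ has a pole or a non-zero value at $t=0$. At a generic point of this divisor, the saturated sky foliation is then regular and transversal to it. Let $M'$ be the local leaf space. The divisor maps submersively to $M'$, so we may assume that the conformal structure of $M'$ is regular at the image point.

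The form $\theta$ defines a holomorphic map from $\overline\cF$ to the bundle of null directions of $M'$. It sends the $t$-lines into light rays. The induced map of the spaces of rays preserves the contact structures, hence is \'etale. So $S(t)=S'(\tau(t))$, where $S'$ is a Jacobi curve of $M'$. As $X\to Y$ is birational, $\tau$ is a local parameter. Therefore $\dot S(0)$ is invertible. The last assertion follows from \eqref{eq:cS}.
\end{proof}

The multiple rulings of $\Sigma$ correspond to the singular points $S^0$ of $Y$, and they have the same multiplicity $\mu$. The function $\det(S-S^0)$ defines a hyperplane section, so
\begin{equation}\label{eq:mu}
2\mu\le d .
\end{equation}
At $t=0$, the right hand side of \eqref{eq:beta} depends only on the function $S^0$ on $\cN$, and not on the branch. We call the ruling {\it integrable} if it vanishes. Let $x$ be a generic linear function of $S-S^0$. Then $Y$ is given near $S^0$ by $\mu$ Puiseux series $S_i(x)$, called its {\it sheets}. We write $c_i(x)$ for the corresponding cubic forms in $\xi$.

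\begin{lem}\label{lem:sing}
\begin{itemize}
\item[\rm(a)] At an integrable ruling, $c_i=c^0+O(x)$, with $c^0$ independent of $i$.
\item[\rm(b)] At a non-integrable ruling, every branch is smooth, with $\dot S(0)$ invertible and $\beta(0)\neq0$.
\item[\rm(c)] Suppose that $S_i-S^0$ and $S_j-S^0$ have the same invertible leading coefficient, and that $S_i-S_j=O(x^N)$. Then $c_i-c_j=O(x^{N-1})$. At an integrable ruling, $c_i-c_j=O(x^N)$.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{eq:beta} and Lemma~\ref{lem:regular}, $\beta(0)$ vanishes on all branches of an integrable ruling, and on no branch of a non-integrable one. This gives (b), and with \eqref{eq:cS} also (a).

For (c), use $x$ as the parameter in \eqref{eq:cS} and \eqref{eq:beta}. The matrices $\partial_xS_i$ and $\partial_xS_j$ have bounded inverses and differ by $O(x^{N-1})$. The terms $J_vS$ differ by $O(x^N)$. In the integrable case we have in addition $\beta=O(x)$, which gains one order.
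\end{proof}

\begin{lem}\label{lem:budget}
Suppose that $m\le2$ and that all $m_i$ equal $2$. Let $\mu_1,\dots,\mu_N$ be the multiplicities of a generic plane section at distinct points, possibly infinitely near, over the multiple rulings. Then $\sum_i(3\mu_i-d)<d$.
\end{lem}

\begin{proof}
A reduced curve $K\equiv rH+bF$ on $\tS$ without fiber components, with $r\ge2$, has a discriminant of degree $(r-1)(rd+2b)\ge0$. Hence $H\cdot K\ge rd/2$. We apply this to $\tT$ if $m=1$, and to $\tT+\tG$ and $\tG$ if $m=2$. With \eqref{eq:count}, the nodes and tacnodes of the plane section on $\Theta\cup\Gamma$ lower its genus by at least $d(d-2)/4$. The genus formula gives
\[ \sum_i\mu_i(\mu_i-1)\le(d-2)^2/2 .\]
For $N=1$ the assertion follows from \eqref{eq:mu}. If it fails for some $N\ge2$, convexity gives
\[ \sum_i\mu_i(\mu_i-1)\ge\frac{d^2(N+1)^2}{9N}-\frac{d(N+1)}3 .\]
For $d\ge4$ the right hand side increases with $N\ge2$. For $N=2$ it equals $d^2/2-d>(d-2)^2/2$, a contradiction.
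\end{proof}

\section{Extension of the cubic form}\label{sec:5}

This section is devoted to the proof of the following theorem.

\begin{thm}[The Extension Theorem]\label{thm:ext}
There is a cubic form $C$ on $\C^4$ with $c=C|_{\Lambda_t}$ for all $t$.
\end{thm}

\subsection{The transcendental case}

Suppose that $\dim Y\ge2$. Then $Y=Q$, or $Y$ is cut out by a hypersurface of degree at least two. So a generic point $v\in\PP^3$ lies on at least two distinct generic lines of $Y$. By Proposition~\ref{prop:match}, $c(v)$ depends only on $v$. It thus defines a rational function $C$, homogeneous of degree three, which is polynomial on the generic line of $Y$.

Suppose that $C$ has an irreducible polar surface $B$. A generic line of $Y$ meets $B$ only in the indeterminacy locus of $C$. Hence $Y$ consists of all contact lines meeting some irreducible curve $K$, which is not a line. For generic $v\in K$, a generic contact line through $v$ meets the indeterminacy locus only in $v$. So $B\cap v^\perp$ is a union of lines through $v$.

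These lines move with $v$, and each meets $B\cap w^\perp$ for every other $w\in K$. Thus $B$ carries two families of contact lines, possibly equal, such that each line of the first meets each line of the second. Such a surface is a plane, a cone or a smooth quadric. A cone of contact lines is a plane. The two reguli of a quadric cannot both consist of contact lines, since the contact distribution is not integrable. So $B$ is the plane $\{\ell=0\}$ spanned by $K$, and $C=A/\ell^r$ with $r\ge1$ and $\ell\nmid A$.

A plane curve tangent to the contact distribution is a line. So the line $B\cap v^\perp$ is transversal to $K$ at $v$. By \eqref{eq:first}, there is an affine function $\lambda$ on $v^\perp$ such that $A-\ell^r\lambda$ vanishes to order $r+2$ at $v$ on this plane. Hence $A|_B$ vanishes to order $r+2$ along $K$. This gives $2(r+2)\le r+3$, which is false. Therefore $C$ is a polynomial.

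\subsection{A Chern class inequality}

We now assume that $Y$ is a curve. Let $\cI\subseteq\cO_{\PP^3}$ be the ideal of all $B$ with $Bc\in\cO_\Sigma(3)$. If $\cI=\cO$, then $c$ extends, because $H^1(\PP^3,\cO(3-d))=0$. Otherwise $\cI$ defines a scheme of pure dimension one, because $\Sigma$ is Cohen--Macaulay. Let $z$ be its degree. We write $\cI\cO_{\tS}=\cJ(-D)$, where $D$ is a divisor and $\cJ$ has finite colength $k$.

\begin{lem}\label{lem:chern}
If $\cI\neq\cO$, then $z\ge d-4$ and $dz\ge D\cdot\big((d-3)H-D\big)+k$.
\end{lem}

\begin{proof}
The pairs $(A,B)\in\cO(d)\oplus\cO(d-3)$ with $A=Bc$ on $\tS$ form a reflexive sheaf $\cE$ of rank two on $\PP^3$. We have an exact sequence
\begin{equation}\label{eq:serre}
0\to\cO\to\cE\to\cI(d-3)\to0 ,
\end{equation}
so that $c_1(\cE)=d-3$ and $c_2(\cE)=z$. On a generic plane $\Pi$, the sheaf $\cE$ is locally free, so the sequence does not split. By Serre duality, $H^1(\Pi,\cI(d-6))\neq0$. This forces $z\ge d-4$.

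The sheaf $\cE$ has a locally free resolution of length one, and it is locally free outside a finite set. The resolution stays exact on $\tS$. Hence the pull-back of $\cE$ is torsion free, with $c_2=dz$. It surjects onto $\cJ((d-3)H-D)$, and the kernel is torsion free of rank one with first Chern class $D$. Whitney's formula gives the second inequality.
\end{proof}

\subsection{Curves of multiplicity at least three}

Let $v$ be a generic point of a component $K$ of $\Gamma\cup\Theta$ of multiplicity at least three. The rulings $L_{t_1},L_{t_2},\dots$ through $v$ are exactly the rulings in $\Pi=v^\perp$. Let $\ell_1,\ell_2,\ell_3$ be equations of the first three in $\Pi$. By \eqref{eq:first}, there is a cubic form $C_v$ on $\Pi$ which agrees with $c$ on these three lines. The formula $R(t)=L_t\cap\Pi$ defines a morphism $R\colon X\to\Pi$. We consider the meromorphic function
\[ f(t):=\frac{c_t-C_v}{\ell_1\ell_2\ell_3}\big(R(t)\big) \]
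on $X$. By Lemmas~\ref{lem:lip} and~\ref{lem:regular}, $f$ is regular wherever $R(t)\neq v$.

\begin{lem}\label{lem:glue}
If $f$ is constant for generic $v\in K$, then $c$ extends.
\end{lem}

\begin{proof}
Adding a multiple of $\ell_1\ell_2\ell_3$ to $C_v$, we achieve $c=C_v$ along $R$. For generic $v,w$, the six chosen rulings meet the line $v^\perp\cap w^\perp$ in distinct points. At these points $C_v=c=C_w$, so $C_v=C_w$ on the line. As $K$ is not a line, three generic planes of the family have no line in common. Successive interpolation gives a cubic form $C$ which agrees with $C_v$ on four of the planes. On any further generic plane, $C-C_w$ vanishes on four lines, hence identically. So $c=C$ on infinitely many curves in $\tS$.
\end{proof}

The point $R(t_i)$ is the $\dot S$-orthogonal complement of $v$ in $\Lambda_{t_i}$. If $K\subseteq\Theta$, it differs from $v$. Then $f$ is constant and $c$ extends. {\bf From now on we may assume that all $m_i$ equal $2$.}

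\begin{prop}
If $m\ge3$, then $c$ extends.
\end{prop}

\begin{proof}
Let $v=v(u_0)\in\Gamma$. Near $t_i$ we have $R=v(u)+xw_i(u)$ with $x=O((u-u_0)^2)$. With $h$ from Lemma~\ref{lem:lip}, the function $(h-C_v)|_\Pi$ vanishes to second order at $v$. So $f$ has the polar part $\vartheta/(u-u_0)$ at each of $t_1,\dots,t_m$, with the same constant $\vartheta$. By Lemma~\ref{lem:glue}, it suffices to exclude that $\vartheta\neq0$ at the generic points of all components of $\Gamma$. We assume that this is the case.

Let $\Gamma_+$ be the component containing $v$. Let $\Gamma_-$ be the component containing the second null points of the rulings through $v$; it may equal $\Gamma_+$. The residue theorem, applied to $f$ times a holomorphic differential, shows that the correspondence $\tG$ between $X$ and the normalization of $\Gamma_+$ annihilates all holomorphic differentials. So it induces the zero map on Jacobians. Hence the divisors formed by the null points of $L_t$ on $\Gamma_+$ are linearly equivalent. Two rulings through a generic point of $\Gamma_-$ thus give two distinct equivalent points, so $\Gamma_+$ is rational. With a global coordinate $u$ on it,
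\begin{equation}\label{eq:f}
f(t)={\rm const}+\vartheta\sum\frac1{u(t)-u_0},
\end{equation}
where the sum runs over the one or two null points of $L_t$ on $\Gamma_+$.

Let $q\neq v$ be a point of $\Gamma_-\cap\Pi$. It is generic on $\Gamma_-$, because $\Gamma_+$ is not planar. At least two rulings through $q$ do not lie in $\Pi$, and $f$ separates them by \eqref{eq:f}. Since $c$ takes a single value at $q$, this forces $\ell_1\ell_2\ell_3(q)=0$. So $m=3$, and there are exactly three such points $q$. The plane $\Pi$ is transversal to $\Gamma_-$ there, since $\dot S(v_+,v_-)\neq0$. Thus $\Gamma$ is an irreducible sextic or a union of two twisted cubics. By \eqref{eq:count} and \eqref{eq:kappa}, $d\ge10$ and $\kappa=2d+2g_X-20$.

\nin{\bf Case 1:} $d=10$. A generic plane section has six points of the form \eqref{eq:sheets}. Together they lower the genus by $36$, so there is no other singular curve. Write $c=h+\gamma_ix^2+O(x^3)$ on the three sheets. If $\gamma_i$ were an affine function of $\lambda_i$, we could absorb these terms into $h$, and then $\vartheta=0$. So, modulo holomorphic functions, $c$ is a unit times $y^2/x^2$, and $\cI=(x^2,y)$ generically along $\Gamma$. Hence $z=12$ and $D=2\tG\equiv4H-4F$. Lemma~\ref{lem:chern} gives $120\ge7\cdot36-128=124$, a contradiction.

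\nin{\bf Case 2:} $d>10$ and $\Gamma$ is irreducible. Sending $t$ to the binary quadric whose roots are the two null points maps $X$ birationally onto a plane cubic. On a branch of $Y$ of multiplicity $a\ge2$, Lemma~\ref{lem:sing} gives $f={\rm const}+O(t^a)$. By \eqref{eq:f} with generic $u_0$, the corresponding branch of the cubic has multiplicity at least $a$. A plane cubic has at most one cusp, so $\kappa\le1$. This contradicts $\kappa\ge2d-20$.

\nin{\bf Case 3:} $d>10$ and $\Gamma_+\neq\Gamma_-$. By \eqref{eq:count}, $\Theta$ has a component $\Theta_0$. It meets each of the three rulings in $\Pi$, so its degree is at least three. For generic $w\in\Theta_0$, the plane $w^\perp$ meets $\Gamma_+$ transversally on each of the two rulings through $w$, and in one more point. If this point moved with $w$, we could take it as $v$. Then $f$ would take the same value on the two rulings through $w$, contrary to \eqref{eq:f}. So it is a fixed point $p_0$, and $\Theta_0$ spans the plane $p_0^\perp$. The same argument for $\Gamma_-$ shows that $p_0\in\Gamma_+\cap\Gamma_-$.

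We choose coordinates in which $p_0=(0,0,1,0)$ and the tangent of $\Gamma_+$ at $p_0$ is $\{\xi=0\}$. The line with $S=\left(\begin{smallmatrix}r&x\\x&y\end{smallmatrix}\right)$ meets $p_0^\perp$ in $(0,1,x,y)$. Since $\Gamma_+$ is tangent to the contact distribution, it has a parametrization
\[ a\mapsto\big(1,\ a,\ G_+-\tfrac12aG_+',\ \tfrac12G_+'\big) \]
with a cubic polynomial $G_+$. After rescaling, $G_+=\frac23a^3+\cdots$. The line meets $\Gamma_+$ exactly when $r$ is a critical value of $G_+(a)-2xa-ya^2$. So the two rulings through $w$ give the two critical values. The square of their difference is a non-zero constant times $(x-q_+(y))^3$. Here $q_+(y)=-\frac14y^2+\cdots$ is the critical value of $\frac12G_+'(a)-ya$.

Suppose that $\Gamma_-$ has the same tangent at $p_0$. Then $x-q_+=k_0(x-q_-)$ on $\Theta_0$, with a constant $k_0$. As $\deg\Theta_0\ge3$, this is an identity, so $G_+'=G_-'$. The critical values agree, so $G_+=G_-$. This contradicts $\Gamma_+\neq\Gamma_-$.

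Otherwise we may assume that the tangent of $\Gamma_-$ is $\{\xi_1=\eta_2=0\}$. The same description then holds for $\Gamma_-$, with $(r,x,y)$ replaced by $(r-x^2/y,\,x/y,\,-1/y)$. Thus
\[ x-q_+(y)=k_0\big(x/y-q_-(-1/y)\big)\quad\text{on }\Theta_0 ,\]
and $x=q_+(y)+O(y)$ for $y\to\infty$. For $\Gamma_+$, both critical points are $y/2+O(y^{1/2})$, which gives $r\sim y^3/12$. For $\Gamma_-$, we get $r=x^2/y+O(y^{3/2})\sim y^3/16$. This contradiction completes the proof.
\end{proof}

\subsection{Extension across the multiple rulings}

It remains to treat the case $m\le2$. Suppose that $\cI\neq\cO$. By Lemma~\ref{lem:lip}, $\cI$ defines a scheme supported on multiple rulings, which we call {\it bad}. Then $D$ is a sum of fibers, so $D^2=0$.

\medskip\nin{\bf Step 1: A local pencil.}
A generic plane meets a bad ruling $L$ at a point where $\cE$ is free. Let $(A,B),(A',B')$ be a generic local basis of $\cE$ on this plane. Then $\cI=(B,B')$ and $c=A/B$, and the plane section has the equation $AB'-A'B=0$ by \eqref{eq:serre}.

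Let $e$ be the intersection number of $\{B=0\}$ with the plane section, and $n$ its intersection number with $\{A=0\}$. Then $L$ contributes $e$ to $H\cdot D$ and $e-n$ to $z$. Let $k_L$ be its contribution to $k$. Lemma~\ref{lem:chern} becomes
\begin{equation}\label{eq:sum}
\sum_L\varepsilon_L\ge0,\qquad\text{where}\quad\varepsilon_L:=3e-dn-k_L .
\end{equation}

As $c$ is regular on all branches, a generic member of the pencil $A-\lambda B$ also has intersection number $e$ with the plane section. Let $n_i\ge1$ be its multiplicities at the base points of the pencil, including infinitely near ones. Let $\mu_i$ be those of the plane section. Noether's formula gives
\[ 3e-dn=\sum_in_i(3\mu_i-dn_i). \]
By \eqref{eq:mu}, a term with $n_i\ge2$ or $\mu_i=0$ is at most $-d$. By Lemma~\ref{lem:budget}, the other terms, taken over all bad rulings, have sum less than $d$. So \eqref{eq:sum} forces $n_i=1$ and $\mu_i\ge1$ throughout.

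Hence $y:=A-\lambda B$ is a local coordinate. We complete it by a generic linear form $x$. Then $B=ay+bx^n$, where $a$ is holomorphic and $b=b(x)$ is a unit. The function
\[ \chi:=x^n/y=\big((c-\lambda)^{-1}-a\big)/b \]
is regular on all branches, and it satisfies the same estimates as $c$ in Lemma~\ref{lem:sing}. Since $\mu_n\ge1$, there is a sheet on which $y$ has order greater than $n-1$ in $x$.

In a suitable chart, the plane section is the image of $Y$ under $S\mapsto S\xi$, with $\xi$ generic. The limits of secants of a curve germ form a finite union of planes, and these avoid the kernel of this map. So the orders of contact between the sheets are the same in $Y$ and in the plane.

\medskip\nin{\bf Step 2: Integrable rulings have $\varepsilon_L<0$.}
By Lemma~\ref{lem:sing}(a), $\chi=\chi_0+O(x)$ on all sheets. On one sheet $\chi$ has order less than one, so $\chi_0\neq0$. Hence $y=x^n/\chi_0+O(x^{n+1})$ on all sheets, and $e=n\mu$.

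If $n\ge2$, all sheets of $Y$ have the same $2$-jet. The hyperplanes containing this jet form at least a pencil, so one of them contains a further point of $Y$. Thus $3\mu<d$, and $\varepsilon_L<0$.

If $n=1$, then $S=S^0+xS^1+O(x^2)$ on all sheets. The difference $\chi_i-\chi_j$ has the order of $(y_i-y_j)/x$, so $\det S^1=0$ by Lemma~\ref{lem:sing}(c). Then $\det(S-S^0)=O(x^3)$, and $3\mu\le d$. The ideal of $L$ contains $\cI$. On $\tS$ it is generated by the entries of $(S-S^0)\xi$, and it has the same divisorial part as $\cI$, since $e=\mu$. The quotient $(S-S^0)\xi/x$ vanishes for $x=0$ and $\xi\in\ker S^1$. So $k_L\ge1$, and $\varepsilon_L<0$.

\medskip\nin{\bf Step 3: Non-integrable rulings, and the case $d>6$.}
Here all branches are smooth, and $y$ has order $n$ on one of them. Let $n\ge2$. A second branch tangent to this one would satisfy
\[ |\chi_i-\chi_j|=\frac{|x|^n\,|y_i-y_j|}{|y_iy_j|}\ge{\rm const}\cdot\frac{|y_i-y_j|}{|x|^2}, \]
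contrary to Lemma~\ref{lem:sing}(c). So $e=\mu+n-1$, and $\varepsilon_L\le3-d/2$ by \eqref{eq:mu}.

Let $n=1$, so that $e=\mu$. If $\mu=2$, then $\varepsilon_L\le6-d$. If $\mu\ge3$, then $\cI$ has colength $\mu-1\ge2$ in the plane. So its image in the conormal bundle $\cO(-1)^2$ of $L$ is a line bundle of negative degree. It cannot surject onto the trivial conormal bundle of any of the $\mu$ fibers over $L$. Hence $k_L\ge\mu$ and $\varepsilon_L\le2\mu-d\le0$.

Suppose that $d>6$. By \eqref{eq:sum}, all bad rulings have $n=1$ and $\mu=d/2$. By Lemma~\ref{lem:budget}, there is only one. Then $z=d/2-1<d-4$, contrary to Lemma~\ref{lem:chern}.

\medskip\nin{\bf Step 4: The case $d\le6$.}
By Step 2 and \eqref{eq:sum}, there is a non-integrable bad ruling $L$. If $m=2$, then $d=6$ and $\delta\ge5$, so the tacnodes exhaust the genus of a plane section and $L$ cannot exist. Hence $m=1$.

By Castelnuovo's bound, $Y$ has arithmetic genus at most $d-4$. If all branches at $L$ were tangent, then $d=6$ and the only singularity of $Y$ would be a tacnode. Step 3 would give $n=1$ and $z=1$, contrary to Lemma~\ref{lem:chern}. So there are two branches with non-proportional derivatives $\dot S,\dot S'$. By \eqref{eq:cS}, the difference of their cubic forms on $L$ satisfies
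\begin{equation}\label{eq:dc}
\Delta c(\xi,\cdot,\cdot)=\beta(\xi)\dot S-\beta'(\xi)\dot S' .
\end{equation}
Each root of $\det(\dot S-\lambda\dot S')$ gives a curve of intersecting pairs of rulings through the node. Their intersection points tend to the kernel of $\dot S-\lambda\dot S'$. By Proposition~\ref{prop:match}, $\Delta c$ vanishes on this kernel.

Suppose that the roots are distinct. We may then take $\dot S={\rm diag}(\lambda_1,\lambda_2)$ and $\dot S'=\mathbf 1$. From $\Delta c_{111}=0$ we get $\beta_1'=\lambda_1\beta_1$, and from the symmetry of \eqref{eq:dc} we get $\beta_1'=\lambda_2\beta_1$. So $\beta_1=0$, and likewise $\beta_2=0$. This contradicts Lemma~\ref{lem:sing}(b).

Hence there is a double root, and the kernel is a common null vector $\xi^0$ of $\dot S$ and $\dot S'$. Let $v(t)\in\Theta$ be the intersection point tending to $\xi^0$. By Lemma~\ref{lem:descent}, the field $V_v$ is the same for both rulings through $v$, so it does not determine $\Lambda$. By Lemma~\ref{lem:circle}, its integral curves are plane sections. They are smooth conics, because $v$ is generically not null. If $\beta(\xi^0)\neq0$, these conics would reach $t=0$ with the null tangent $\xi^0$. But a smooth plane section of a quadric is nowhere tangent to a generator. Thus $\beta(\xi^0)=0$, and likewise $\beta'(\xi^0)=0$. A third branch is non-tangent to one of the first two, so it has the same null vector $\xi^0$.

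We take $S^0=0$ and $\xi^0=(0,1)$. By \eqref{eq:dc}, $\Delta c$ is a non-zero multiple of $\xi_1^3$. By Proposition~\ref{prop:match} and continuity, $\Delta c$ vanishes where another ruling meets $L$. So all such rulings pass through $\xi^0$.

Consider $S_{22}/\det S$, a quotient of two linear forms on $\PP^4$. It is regular on the branches at $L$, where $S_{22}=O(t^2)$. Its other possible poles are the other rulings meeting $L$. We choose the chart such that $S$ is finite there. Then $S_{11}\neq0=S_{12}$ at these points, and $\det S$ has order at most $d-4\le2$. As $S_{22}=(\det S+S_{12}^2)/S_{11}$, the quotient is regular there too. So it is constant and $Y$ lies in a hyperplane. This contradiction completes the proof of Theorem~\ref{thm:ext}.\qed

\section{Flatness of the space of light rays}\label{sec:6}

In this section we prove Theorem~\ref{thm:struct}. The lines of $Y$ lie on no cubic surface. So the form $C$ is unique, real on real rays, and holomorphic in $\gamma$ after shrinking $\cN$. We define a connection on the contact distribution, along the contact directions, by
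\[ \omega(\nabla_av,w)=\omega(J_av,w)-C(a,v,w). \]
It preserves $\omega$ and defines a contact projective structure with vanishing contact torsion. By \eqref{eq:c}, the skies are totally geodesic.

We use the following result of Fox (\cite{Fo05}). In dimension five, such a structure is locally isomorphic to $\PP(\R^6)$ with its contact lines if and only if its Weyl tensor vanishes. The Weyl tensor is the totally trace-free part of the curvature $\mathcal R$.

Define a cubic vector field $\mathcal A$ on $\C^4$ by
\[ \omega(\mathcal A(v),w)=\omega(\mathcal R(v,w)v,v). \]
Then $\mathcal A(v)\in v^\perp$, and the trace terms of $\mathcal R$ do not contribute to $\mathcal A(v)\wedge v$. The Weyl tensors form an irreducible ${\rm Sp}_4$-module, on which this expression is not identically zero. So the Weyl tensor vanishes if $\mathcal A(v)\wedge v=0$ for all $v$.

\begin{lem}\label{lem:A}
For $v\in\Lambda$ we have $\mathcal A(v)\in\Lambda$. Moreover, $\mathcal A(v_\pm)\in\C v_\pm$.
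\end{lem}

\begin{proof}
The first assertion holds because $\Lambda$ is Lagrangian and parallel along the sky. For the second, we pull $\nabla$ back to $\cF$ and use the notation of Lemma~\ref{lem:null}. We have $\omega(\alpha,w)=C(v,v,w)$ for $w\in\Lambda$. Differentiating the case $w=v$ with respect to $t$, we obtain the same equation for $w=\dot v$. So $\nabla_Vv\in\C v$.

By Lemma~\ref{lem:null}(b), the form $\omega(\nabla v,v)$ also vanishes on $U$, hence on $\cD$. Its exterior derivative, evaluated on $(V,U)$, gives $\omega(\mathcal R(v,\dot v)v,v)=0$. Thus $\mathcal A(v)$ is orthogonal to $\Lambda+\C\dot v=v^\perp$.
\end{proof}

\begin{prop}\label{prop:flat}
The contact projective structure is flat.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:A}, $\mathcal A(v)\wedge v=0$ at every point which lies on two lines of $Y$. This proves the assertion if $\dim Y\ge2$.

Let $Y$ be a curve. Then $\mathcal A(v)\wedge v$ defines a section $E$ of a line bundle of class $4H-dF$ on $\tS$. Suppose that $E\neq0$. Its divisor has $H$-degree $3d$ and contains $\tG+\tT$. In particular, $j\le2$ in \eqref{eq:count}.

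Let $m\ge2$. The vector field on $\PP^3$ induced by $\mathcal A$ is tangent to the rulings of two sheets \eqref{eq:sheets}. These sheets have distance $O(x^2)$, and their rulings have different directions. So the field is $O(x^2)$ on them, and the divisor of $E$ contains $2\tG$. Then $j=0$ and $d=4m-2$. By \eqref{eq:delta}, $2m(m+3)\le3(4m-2)$, which is impossible.

Let $m=1$. A generic secant of a component of $\Theta$ does not lie on $\Sigma$, so $2m_i\le d$. By \eqref{eq:count}, $j=2$ and $m_1=m_2=d/2$. For generic $v\in\Theta$, the plane $v^\perp$ contains $m_1+1$ points of $\Theta$. The genus formula for a plane section gives
\[ (m_1+1)m_1(m_1-1)\le(2m_1-1)(2m_1-2), \]
so $m_1=2$ and $d=4$. Then $Y$ is a rational normal curve, $H\cdot\tG=6$ by \eqref{eq:kappa}, and $H\cdot\tT\ge6$. So the divisor of $E$ equals $\tG+\tT$. Let $\sigma$ be the equation of $\Sigma$. Its Hamiltonian vector field $\mathcal A_\sigma$ is also cubic and tangent to the rulings. It defines a non-zero section of the same bundle, which vanishes on $\tG+\tT$.

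In all cases, $(\mathcal A-\lambda\mathcal A_\sigma)(v)\wedge v$ thus vanishes on $\Sigma$ for some $\lambda$, where $\lambda=0$ unless $d=4$. This quartic is zero for $d>4$. For $d=4$ it is $\sigma$ times a constant bivector. The wedge product of this bivector with every $v$ vanishes, so it is zero as well. Pairing with $v$ and using Euler's formula, we get $\lambda\sigma=0$. Hence $\mathcal A(v)\wedge v=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:struct}]
Consider a non-empty open set on which the Weyl quartic is not a square. By Proposition~\ref{prop:linear}, the generic Jacobi curve lies in no hyperplane. By Proposition~\ref{prop:flat}, an open set of rays is an open subset of $\PP(\R^6)$, in which the skies are open subsets of Lagrangian planes. In affine Darboux coordinates, these planes are the graphs of polynomials $\phi(x,\cdot)$ of degree at most two. So $\phi$ is a quadratic eikonal on a non-empty open subset.
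\end{proof}

\section{Quadratic eikonals and plane waves}\label{sec:7}

We now return to Maxwell's equations and prove Theorem~\ref{thm:main}.

\subsection{An auxiliary scalar operator}

Let $\phi$ be a quadratic eikonal. We homogenize in $p$, so that $d_x\phi$ identifies $T_xM$ with a four-dimensional space of conics. As a spinor matrix, $d_x\phi$ has rank one. By unique factorization and reality, $d_x\phi=\pm\pi\bar\pi$, where $\pi$ is linear in $p\in\C^3$. Let $p_+$ span the kernel of $\pi$, and put $p_-=\overline{p_+}$. The four entries are independent, so $p_+\neq p_-$ in $\PP^2$. Hence $T_xM$ is the space of all real conics through $p_\pm$.

\begin{prop}\label{prop:scalar}
There is a real vector field $A$ with $\Box\phi+A^a\nabla_a\phi=0$, and $\Box+A^a\nabla_a$ is a Huygens operator.
\end{prop}

\begin{proof}
At $p=p_+$ we have $\nabla_a\nabla_b\phi=\pm(\nabla_a\pi_B)\bar\pi_{B'}$. This tensor is symmetric, so it lies in the symmetric square of a totally null plane. It is therefore trace free. Thus the real conic $\Box\phi$ passes through $p_\pm$, which defines $A$.

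The functions $e^{i\tau\phi}$ are exact solutions, so we can take $a=1$ in \eqref{eq:G}. The Cauchy data of $G$ show that, up to a constant factor, $b_0$ is the Jacobian defined by
\begin{equation}\label{eq:b0}
d\phi\wedge d\phi_{p_1}\wedge d\phi_{p_2}=b_0\,{*}d\phi .
\end{equation}
So $b_0\,dp_1\wedge dp_2$ is proportional to $(\pi_Ad\pi^A)\wedge(\bar\pi_{A'}d\bar\pi^{A'})$. The two factors are proportional to $\det(p_\pm,p,dp)$. Hence $b_0$ is a function of the base point times $\det(p,p_+,p_-)$, and in particular affine in $p$.

The phase in \eqref{eq:G} is quadratic. So the tail on the light cone is a constant times $b_1(y,p)\,|\det\Delta S|^{-1/2}$. It stays bounded as $x$ tends to $y$ along the ray, which forces $b_1=0$. By analyticity the tail vanishes on the whole cone. By Hadamard's criterion (\cite{Gu88}), it vanishes identically.
\end{proof}

\begin{prop}\label{prop:wave}
If $g$ has a quadratic eikonal and its Bach tensor vanishes, then $g$ is conformal to a plane wave near a generic point.
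\end{prop}

\begin{proof}
By Proposition~\ref{prop:scalar} and (H3), the real $2$-form $dA$ has zero energy-momentum tensor. So $dA=0$, and locally $A=\nabla\log f$. Both $f\,{*}d\phi$ and, by \eqref{eq:b0}, $b_0\,{*}d\phi$ are closed. Hence $\ell:=b_0/f$ is constant along light rays and defines a function on $\cN$.

This function is affine in $p$ on each sky, and $c=0$. So the quadratic form $v\mapsto J_vJ_v\ell$ vanishes on all $\Lambda_t$. It is zero, because the generic Jacobi curve is not a conic. The Heisenberg commutation relations now show that $\partial_u\ell$ is constant, so $\ell$ is a linear combination of $1,p,q$ and $u-\frac12pq$. Thus $\ell$ comes from a linear form on $\R^6$. On each sky, this form vanishes at $p_\pm$.

We pass to the affine chart $\ell=1$. Then $p_\pm$ lie at infinity, so $T_xM$ contains all affine functions of $p$. The quadratic part of $\phi$ therefore depends on one variable only. In suitable coordinates on $M$,
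\[ \phi=w+x^ip_i+\tfrac12S(u)(p,p). \]
Hence $g$ is conformal to $-2\,du\,dw+\dot S(u)^{-1}(dx,dx)$.
\end{proof}

\subsection{Smooth metrics}\label{subsec:smooth}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We claim that the Weyl quartic is a square at every point. For analytic $g$, this follows from Theorem~\ref{thm:struct}, (H1) and Proposition~\ref{prop:wave}, since plane waves have type N or O.

Let $g$ be smooth, and suppose that the claim fails on a coordinate domain. For each non-empty open subset, consider the radical ideal of real differential polynomials which vanish there on the components of $g$. By the Ritt--Raudenbush basis theorem, one of these ideals is maximal among them. This ideal $\mathfrak p$ is prime.

Choose a characteristic set of $\mathfrak p$ for an orderly ranking, and a point of the corresponding subset where its initials and separants do not vanish. Solving for the leading derivatives near the jet of $g$, we obtain a passive orthonomic real analytic system. By Riquier's existence theorem (see \cite{Ri50} for these facts), $\mathfrak p$ has a real analytic zero $g'$ with the same $2$-jet as $g$ at this point.

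The Taylor coefficients of the tail of $d_xd_yG$ along the diagonal are universal polynomials in the jets of the metric and in $(\det g)^{-1}$. They vanish for $g$, hence for $g'$. The tail for $g'$ is analytic, so Maxwell's equations satisfy Huygens' principle for $g'$. Since the Weyl tensors of $g$ and $g'$ agree at the chosen point, this contradicts the analytic case.

So only the types O, N and D occur. Among these, type D is an open condition, and it is excluded by (H2). Again by (H2), $g$ is locally conformal to a plane wave where the Weyl tensor is non-zero. It is conformally flat on the interior of the complement.
\end{proof}

\section{Perspectives}\label{sec:8}

\subsection{Systems}

Outside the types O, N and D, Theorem~\ref{thm:struct} and Proposition~\ref{prop:scalar} determine, near generic points, the analytic metrics which carry a Huygens system. They do not determine the systems on a given metric. We have used only the leading pole of the continued tail, and the lower order poles contain the conditions on the connection and the potential.

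\subsection{Higher dimensions}

Proposition~\ref{prop:match} has an analog in every even dimension, at conjugate pairs of multiplicity one. In dimension at least six, there are Jacobi curves all of whose conjugate pairs have higher multiplicity without being full foci. It would be interesting to know what replaces the Extension Theorem for such curves.

\end{document}
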